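\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathbf B}
\newcommand{\Bup}{\mathbf B^{\mathrm{up}}}
\newcommand{\E}{\mathsf E}
\newcommand{\G}{\mathsf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\bi}{\mathbf i}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bm}{\mathbf m}
\newcommand{\bp}{\mathbf p}
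\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lt}{\operatorname{lt}}

\begin{document}

\title[Serre relations, global bases and real modules]
{Serre relations, global bases and real modules over quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the half of the quantum group of a symmetrizable Kac--Moody algebra, with generators $\xi_i$, and let $R$ be any quiver Hecke algebra categorifying it. We prove that three conditions on a non-zero homogeneous element $u\in A$ are equivalent: $u$ satisfies a non-trivial relation $\sum_k\gamma_ku^k\xi_iu^{n-k}=0$ with each generator; all powers of $u$ are proportional to elements of the upper global basis; all powers of $u$ are proportional to classes of simple $R$-modules. In particular, the class of a real simple module with an affinization lies in the upper global basis, in every type and every characteristic. We also prove Leclerc's product formula for these elements, and show that in finite type both bases are compatible with every valuation of $A$.
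\end{abstract}

\maketitle

\section*{Introduction}

By theorems of Khovanov--Lauda and Rouquier \cite{KL09,KL11,R08}, the finite-dimensional graded modules over a quiver Hecke algebra $R$ categorify the half $A$ of a quantum group. Thus $A$ has two distinguished bases: the upper global basis $\Bup$, and the basis $\B_R$ of self-dual simple modules. They coincide for symmetric quiver Hecke algebras in characteristic zero \cite{R11,VV}. In general they do not. In non-symmetric types the characters of elements of $\Bup$ can have negative coefficients \cite{Tsu}, and already in type $A$ the basis $\B_R$ depends on the characteristic \cite{Wil}.

A simple module $M$ is \emph{real} if $M\circ M$ is simple. Kashiwara and Park \cite{KP} defined affinizations over arbitrary quiver Hecke algebras, and showed that real simple modules with an affinization have the same theory of R-matrices as in the symmetric case. It is natural to ask which elements of $A$ these modules represent. Earlier answers concern cluster monomials. These are classes of real simple modules in the symmetric case \cite{KKKO}, and they lie in $\Bup$ in all types \cite{Qin1,McN}. For non-symmetric $R$, the lack of affinizations has obstructed the study of the corresponding modules \cite{KKOP1}. Moreover, real modules are known to be cluster monomials only in special cases, such as acyclic type \cite{Sak}.

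We answer the question by a condition which mentions neither bases nor modules. Let $\xi_i$ $(i\in I)$ be the Chevalley generators of $A$. We call a non-zero homogeneous $u\in A$ a \emph{Serre element} if for each $i\in I$ there is an $n$ such that
$$u^n\xi_i,\quad u^{n-1}\xi_iu,\quad\ldots,\quad \xi_iu^n$$
are linearly dependent. The quantum Serre relations say that the generators are Serre elements. We call a simple module $M$ \emph{strongly real} if $M^{\circ n}$ is simple for all $n$. Likewise, $b\in\Bup$ is \emph{real} if $b^2\in q^\Z\Bup$, and \emph{strongly real} if $b^n\in q^\Z\Bup$ for all $n$. A real simple module with an affinization is strongly real, so the two notions agree in the symmetric case.

\begin{main}
Let $R$ be a quiver Hecke algebra of any symmetrizable type, over any field and with any parameters. For a non-zero homogeneous $u\in A$, the following are equivalent.
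\begin{enumerate}[{\rm(a)}]
\item $u$ is a Serre element.
\item $u$ is proportional to a strongly real element $b$ of $\Bup$.
\item $u$ is proportional to the class of a self-dual strongly real simple $R$-module $M$.
\end{enumerate}
In this case $[M]=b$.
\end{main}

The theorem and its proof have the following consequences.
\begin{enumerate}[(i)]
\item The class of every self-dual real simple module with an affinization lies in $\Bup$. Its character is that of a simple module over every field and for all parameters (Corollary~\ref{cor:aff}).
\item The quantum Laurent phenomenon suffices to place cluster monomials in both bases, for any cluster structure with homogeneous variables on a quantum unipotent subgroup (Corollary~\ref{cor:cluster}).
\item The product formula conjectured by Leclerc \cite{Lec} holds for all strongly real elements in all types (Theorem~\ref{th:Lec}). It was proved in \cite{KKKO} for symmetric types; see \cite{Qin2} for an analogue concerning cluster variables.
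\item In finite type, both bases are compatible with every valuation of $A$ (Theorem~\ref{th:val}).
\end{enumerate}
In the non-symmetric case we do not show that real implies strongly real, and we do not construct affinizations.

For symmetric $R$, the implication (c)$\Rightarrow$(a) is implicit in \cite[Th.~4.1.1]{KKKO}. The case $n=1$ of condition (a) concerns normal elements, which were described by Caldero \cite{Cal} in finite type. As far as we know, the implication (a)$\Rightarrow$(b) is new even in type $A$.

The proof runs as follows. A word in $I$ gives a Feigin homomorphism from $A$ to a quantum torus, so each element of $A$ has a Newton polytope. In Section~\ref{sec:poly} we factor permutations in two ways, and deduce that a basis element is determined by the vertex of its polytope in any given generic direction. In Section~\ref{sec:val} we show that the extreme eigenvalues of conjugation by a Serre element are valuations, and that valuations can be read off from Newton polytopes. This leaves room for only one basis element in the expansion of a Serre element. In Section~\ref{sec:serre} a uniform bound on characters gives the converse. Sections~\ref{sec:app} and~\ref{sec:ex} contain applications and examples.

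Several ideas come from elsewhere. Compatibility of bases with the valuations attached to clusters appears in \cite{KK,KKOP2,FO}. For theta functions, compatibility with all tropical valuations is the valuative independence of \cite{CMMM}. Polytopes were attached to characters of quiver Hecke modules in \cite{TW}. Rigidity of quantum tori was applied to $A$ in \cite{Yak}. The reduction of $\Bup$ to symmetric type is Lusztig's folding, as in \cite{McN}.

\section{Preliminaries}

\subsection{Quantum groups}
Fix a symmetrizable Cartan datum with finite index set $I$ and $(\al_i,\al_i)\in2\Z_{>0}$. We write $h_i$, $\La_i$ and $s_i$ for the simple coroots, fundamental weights and simple reflections. The quantum integers $[n]_i$ are taken at $q_i=q^{(\al_i,\al_i)/2}$.

Let $\K$ be an algebraic closure of $\mathbb Q(q)$, and let $A=\bigoplus_\beta A_\beta$ be the graded dual of $U_q^-(\mathfrak g)$ over $\K$. For $u\in A$ and $\nu\in I^n$, put $u_\nu=\langle u,f_{\nu_1}\cdots f_{\nu_n}\rangle$. The product of $A$ is the quantum shuffle product
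\begin{equation}\label{eq:shuffle}
(uu')_\nu=\sum_{J\subset[1,n]}q^{-d(J)}\,u_{\nu|_J}\,u'_{\nu|_{J^c}},\qquad
d(J)=\sum_{a<b,\ a\notin J,\ b\in J}(\al_{\nu_a},\al_{\nu_b}).
\end{equation}
If $\xi_i$ is dual to $f_i$, then $f_i\mapsto\xi_i$ is an algebra isomorphism from $U_q^-(\mathfrak g)$ to $A$. The basis $\Bup$ is dual to the lower global basis. By \cite[\S5]{K93a}, for $b\in\Bup$,
\begin{equation}\label{eq:max}
\langle b,f_i^{(h)}\,\cdot\,\rangle\in\Bup\quad\text{if $h$ is maximal such that this functional is non-zero.}
\end{equation}

\subsection{Quiver Hecke algebras}
Let $R=\bigoplus R(\beta)$ be a quiver Hecke algebra for this Cartan datum, with generators $e(\nu)$, $x_k$, $\tau_l$ as in \cite[\S1.2]{KP}. We use the following facts \cite{KL09,KL11,R08}.

For any choice of reduced expressions, the elements $\tau_wx_1^{a_1}\cdots x_n^{a_n}e(\nu)$ form a basis. The algebra $R(n\al_i)$ has one simple module up to shift; it is absolutely simple, of graded dimension $[n]_i!$. The rule $[M]_\nu=\dim_qe(\nu)M$ identifies the Grothendieck ring, extended to $\K$, with $A$. Each simple module has a unique self-dual shift, whose character is invariant under $q\mapsto q^{-1}$. The classes of these shifts form the basis $\B_R$.

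\begin{lemma}\label{lem:powers}
A real simple module $M$ with an affinization is strongly real.
\end{lemma}
\begin{proof}
By \cite[Prop.~2.10]{KP}, for a simple $N$ the head of $M\circ N$ is simple, occurs once in $M\circ N$, and is isomorphic to the socle of $N\circ M$, up to shifts. Apply this to $N=M^{\circ(n-1)}$ and use induction.
\end{proof}

\subsection{Folding}
Say that $g\in\Z[q^{\pm1}]$ is a \emph{trace} of $\tilde g\in\Z_{\ge0}[q^{\pm1}]$ if each coefficient of $g$ is the trace of an operator of finite order on a space whose dimension is the corresponding coefficient of $\tilde g$. Then $\tilde g$ bounds the absolute values of the coefficients of $g$, and a coefficient $1$ of $\tilde g$ gives a coefficient $\pm1$ of $g$.

\begin{theorem}[{\cite[Ch.~12--14]{Lus}}]\label{th:fold}
There is a symmetric Cartan datum with an automorphism $\sigma$ whose orbits are indexed by $I$, such that distinct simple roots in one orbit are orthogonal and $\al_i\mapsto\sum_{j\in i}\al_j$ is an isometry. Let $\tilde A$ be its half quantum group. There is a bijection $b\mapsto\tilde b$ from $\Bup$ to the $\sigma$-fixed part of the upper global basis of $\tilde A$ with the following properties.
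\begin{enumerate}[{\rm(i)}]
\item $\langle b,f_{i_1}^{(h_1)}\cdots f_{i_r}^{(h_r)}\rangle$ is a trace of $\langle\tilde b,\prod_{j\in i_1}f_j^{(h_1)}\cdots\prod_{j\in i_r}f_j^{(h_r)}\rangle$.
\item The coefficient of $b''$ in $bb'$ is a trace of the coefficient of $\tilde b''$ in $\tilde b\tilde b'$.
\end{enumerate}
\end{theorem}

By \cite{R11,VV}, the upper global basis of $\tilde A$ equals $\B_{\tilde R}$ for a symmetric quiver Hecke algebra $\tilde R$ in characteristic zero. All simple $\tilde R$-modules have affinizations \cite[Rem.~2.3]{KP}.

\section{Newton polytopes}\label{sec:poly}

\subsection{Feigin homomorphisms}
Let $\bi=(i_1,\ldots,i_r)$ be any word in $I$, and let $\epsilon_1,\ldots,\epsilon_r$ be the standard basis of $\Z^r$. Put
$$\wt\bh=\sum_kh_k\al_{i_k},\qquad \la(\bg,\bh)=\sum_{k<l}(\al_{i_k},\al_{i_l})(g_kh_l-g_lh_k).$$
If $\bh\ne0$ has weight zero and $h_k$ is its first non-zero entry, then $\la(\epsilon_k,\bh)=-h_k(\al_{i_k},\al_{i_k})$. Hence
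\begin{equation}\label{eq:nondeg}
\text{a vector $\bh$ is determined by $\wt\bh$ and $\la(\bh,\cdot)$.}
\end{equation}
Let $T$ be the $\K$-algebra with basis $t^\bh$ $(\bh\in\Z^r)$ and product
$$t^\bg t^\bh=q^{(\la(\bg,\bh)-(\wt\bg,\wt\bh))/2}\,t^{\bg+\bh}.$$
It is a noetherian domain graded by $\wt$, and $t^\bg t^\bh=q^{\la(\bg,\bh)}t^\bh t^\bg$.

For $\bh\in\Z_{\ge0}^r$, let $\nu(\bh)=(i_1^{h_1},\ldots,i_r^{h_r})$, regarded as a word divided into $r$ \emph{blocks}. Put $[\bh]!=\prod_k[h_k]_{i_k}!$ and
$$c_\bh(u)=u_{\nu(\bh)}/[\bh]!,\qquad \Psi(u)=\sum_\bh c_\bh(u)\,t^\bh .$$
The shuffles of $i^a$ with $i^{b}$ contribute $q_i^{-ab}[a+b]_i!/([a]_i![b]_i!)$ to \eqref{eq:shuffle}. It follows that $\Psi\colon A\to T$ is an algebra homomorphism, the \emph{Feigin homomorphism}.

For $Y\in T$, let $\supp Y$ be its set of exponents and $P(Y)$ the convex hull of $\supp Y$. For $u\in A$ we apply these notations to $\Psi(u)$.

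Let $\E$ be the monoid generated by the $\epsilon_l-\epsilon_k$ with $k<l$ and $i_k=i_l$. We write $\bg\preceq\bh$ if $\bh-\bg\in\E$. A linear form $\omega$ on $\mathbb R^r$ is \emph{regular} if it has no zero on $\E\setminus\{0\}$. Regular forms are dense.

Fix a form $\eta$ whose values $\eta(\epsilon_1)>\cdots>\eta(\epsilon_r)$ are linearly independent over $\mathbb Q$. Let $\lt Y$ be the point of $\supp Y$ at which $\eta$ is largest. Then $\lt(YZ)=\lt Y+\lt Z$.

\subsection{Admissible bases}
We call a family of Laurent polynomials \emph{bounded} if one series in $\Z_{\ge0}((q))$ bounds the absolute values of the coefficients of all its members.

\begin{definition}
A homogeneous basis $\B$ of $A$, with characters over $\Z[q^{\pm1}]$, is \emph{admissible} if for every word $\bi$ the set $\B_\bi=\{b\in\B\mid\Psi(b)\ne0\}$ satisfies the following.
\begin{enumerate}[({B}1)]
\item For regular $\omega$ and $b\in\B_\bi$, the maximum of $\omega$ on $\supp b$ is attained at a single point $\bp_\omega(b)$, where the coefficient of $\Psi(b)$ is $\pm1$. The map $\bp_\omega$ is injective on $\B_\bi$.
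\item For $b\in\B_\bi$, the set $\supp b$ has a least element $\ba^-(b)$ and a greatest element $\ba^+(b)$ for $\preceq$.
\item For each $\be\in\E$ and each sign, the polynomials
$q^{\la(\ba^\pm(b),\be)/2}\,c_{\ba^\pm(b)\mp\be}(b)$ $(b\in\B_\bi)$
form a bounded family.
\end{enumerate}
\end{definition}

Note that $\ba^-(b)=\lt b$, and that this is also the lexicographically largest point of $\supp b$. The \emph{constituents} of $u\in A$ are the elements of $\B_\bi$ that occur in its expansion in $\B$.

\begin{lemma}\label{lem:const}
Let $\B$ be admissible and let $u$ be homogeneous with $\Psi(u)\neq0$.
\begin{enumerate}[{\rm(i)}]
\item $P(b)\subset P(u)$ for each constituent $b$, and each vertex of $P(u)$ lies in the support of exactly one constituent.
\item If $b\in\B_\bi$ and $\lt b=\lt u$, then $b$ is a constituent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega$ be regular, and choose a constituent $b$ with $\omega(\bp_\omega(b))$ maximal. By (B1), no other constituent has $\bp_\omega(b)$ in its support, so $\bp_\omega(b)\in\supp u$. Now (i) follows from the density of regular forms, and (ii) follows by taking $\omega=\eta$.
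\end{proof}

\begin{theorem}\label{th:simple}
The basis $\B_R$ is admissible, and its coefficients in {\rm(B1)} are $1$.
\end{theorem}
\begin{proof}
Write $e(\bh)=e(\nu(\bh))$, $N_\bh=\bigotimes_kR(h_k\al_{i_k})$ and $\mathfrak S_\bh=\prod_k\mathfrak S_{h_k}$.

\emph{Step 1: two factorizations.}
Let $w$ be a permutation with $w\nu(\bh)=\nu(\bh')$. Each strand $s$ of $w$ starts in a block $k(s)$ of $\bh$ and ends in a block $l(s)$ of $\bh'$. Define elements of $\E$ by
$$\be^+(w)=\sum_{l(s)>k(s)}(\epsilon_{l(s)}-\epsilon_{k(s)}),\qquad
\be^-(w)=\sum_{l(s)<k(s)}(\epsilon_{k(s)}-\epsilon_{l(s)}).$$
Then $\bh'=\bh+\be^+(w)-\be^-(w)$.

Place each strand $s$ in the block $\max(k(s),l(s))$, keeping the initial order within each block. This gives the word $\nu(\bh+\be^+(w))$. Two strands which do not cross in $w$ are still in their initial order in this word. Hence the resulting factorization of $w$ is additive in length. The same holds with $\min$ in place of $\max$. Therefore:
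\begin{equation}\label{eq:factor}
\parbox{.8\textwidth}{for one reduced expression $\tau_we(\bh)$ factors through $e(\bh+\be^+(w))$, and for another it factors through $e(\bh-\be^-(w))$.}
\end{equation}

\emph{Step 2: {\rm(B1)} and {\rm(B2)}.}
Let $S$ be a self-dual simple module, let $\omega$ be regular, and let $\bh$ maximize $\omega$ on $\supp[S]$. Since $S$ is simple, $e(\bh')S=e(\bh')Re(\bh)S$ for every $\bh'$.

Suppose $\omega(\bh')=\omega(\bh)$, so that $\omega(\be^+(w))=\omega(\be^-(w))$ for every $w$ as above. If this number is non-zero, one of the two intermediate points in \eqref{eq:factor} has a larger value of $\omega$ than $\bh$. We choose that reduced expression, and then $\tau_we(\bh)$ kills $S$. If the number is zero, then $\be^\pm(w)=0$ by regularity, so $\bh'=\bh$ and $w\in\mathfrak S_\bh$. Thus the maximizer $\bh$ is unique.

We also see that $e(\bh)Re(\bh)$ is the sum of $N_\bh$ and a subspace which kills $S$, and this subspace depends only on $\omega$ and $\bh$. Hence $e(\bh)S$ is the simple $N_\bh$-module, and $c_\bh([S])=1$ by self-duality. Moreover, $\omega$ and $\bh$ determine the $e(\bh)Re(\bh)$-module $e(\bh)S$, and so they determine $S$. This proves (B1).

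For $\omega=\eta$, \eqref{eq:factor} shows that a suitable $\tau_we(\bh)$ kills $S$ whenever $\be^-(w)\ne0$. Hence $\supp[S]\subset\bh+\E$. The form $-\eta$ gives the greatest element.

\emph{Step 3: {\rm(B3)}.}
We treat $\ba=\ba^-([S])$; the other case is its mirror image. Put $\bh=\ba+\be$ and $V=e(\ba)S$. The module $Re(\ba)\otimes_{N_\ba}V$ maps onto $S$. Its $e(\bh)$-part is $\bigoplus_w\tau_wV$, where $w$ is minimal in $w\mathfrak S_\ba$ and $w\nu(\ba)=\nu(\bh)$.

The condition $\be^-(w)=0$ says that
$$w^{-1}[1,h_1+\cdots+h_k]\subset[1,a_1+\cdots+a_k]\quad\text{for all $k$.}$$
It defines a lower set for the Bruhat order, stable under $\mathfrak S_\bh$ on the left and $\mathfrak S_\ba$ on the right. So the corresponding summands form an $N_\bh$-submodule $W$, independent of the reduced expressions. By Step 2, $W$ maps onto $e(\bh)S$. Counting composition factors over $N_\bh$, we get $c_\bh([S])\le\dim_qW/[\bh]!$ coefficientwise.

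Let $\bm_k\in\Z_{\ge0}^r$ record the numbers of strands going from block $k$ of $\ba$ to the blocks of $\bh$. The shuffle computation which shows that $\Psi$ is multiplicative gives
\begin{equation}\label{eq:bound}
\frac{\dim_qW}{[\bh]!}=\sum_{(\bm_k)}q^\kappa\prod_k\frac{[a_k]_{i_k}!}{[\bm_k]!},
\qquad\text{where }t^{\bm_1}\cdots t^{\bm_r}=q^\kappa t^\bh .
\end{equation}
Here $\bm_k=a_k\epsilon_k+\bff_k$, where $\bff_k$ is a sum of $n_k$ vectors $\epsilon_l-\epsilon_k$ with $l>k$ and $i_l=i_k$, and $\sum_k\bff_k=\be$. Only finitely many families $(\bff_k)$ occur as $S$ varies. Fix one of them, and write $O(1)$ for terms bounded independently of $S$.

We have $\la(\epsilon_k,\bff_l)=0$ for $k<l$, and $\la(\epsilon_k,\bff_k)=n_k(\al_{i_k},\al_{i_k})$. Hence
$$\kappa=-\tfrac12\sum_{k<l}a_l\la(\epsilon_l,\bff_k)+O(1).$$
The $k$-th multinomial coefficient in \eqref{eq:bound} has lowest degree $-\frac12a_k\la(\epsilon_k,\bff_k)+O(1)$. After division by its lowest term, it is bounded by $(1-q_{i_k}^2)^{-n_k}$. These degrees and $\kappa$ add up to $-\frac12\la(\ba,\be)+O(1)$, which proves (B3).
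\end{proof}

Let $\tilde\bi$ be the word obtained from $\bi$ by replacing each letter by a list of its orbit. Let $\tilde\bh$ be obtained from $\bh$ by repeating the entries accordingly. Then $\la(\tilde\bg,\tilde\bh)=\la(\bg,\bh)$, and $\tilde\bg\preceq\tilde\bh$ if and only if $\bg\preceq\bh$. The automorphism $\sigma$ acts on the exponents for $\tilde\bi$, and the $\tilde\bh$ are its fixed points. A form $\omega$ has a unique $\sigma$-invariant extension $\tilde\omega$ with $\tilde\omega(\tilde\bh)=\omega(\bh)$. Averaging over $\sigma$ shows that $\tilde\omega$ is regular when $\omega$ is.

\begin{theorem}\label{th:upper}
The basis $\Bup$ is admissible, and its coefficients in {\rm(B1)} are $1$. The support of $b\in\Bup$ for $\bi$ is non-empty if and only if that of $\tilde b$ for $\tilde\bi$ is non-empty. In this case $\bp_{\tilde\omega}(\tilde b)=\widetilde{\bp_\omega(b)}$ for regular $\omega$.
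\end{theorem}
\begin{proof}
By Theorem~\ref{th:fold}, $c_\bh(b)$ is a trace of $c_{\tilde\bh}(\tilde b)$. The support of $\tilde b$ is $\sigma$-stable. Suppose it is non-empty. By Theorem~\ref{th:simple} for $\tilde R$, the maximizer of $\tilde\omega$ on it is unique and has coefficient $1$. It is therefore of the form $\tilde\bh$, and $c_\bh(b)=\pm1$. This gives the last two assertions, and (B1)--(B3) descend from $\tilde b$ to $b$.

It remains to determine the signs. By (B2), appending letters to $\bi$ only appends zeros to $\ba^-(b)$. Append many copies of a list of $I$. Since $\ba^-(b)$ is lexicographically largest, \eqref{eq:max} shows that its coefficient is $1$.

Now let $b'$ be the constituent of $b$ in $\B_R$ with $\lt b'=\lt b$. It occurs with coefficient $1$. By Lemma~\ref{lem:const}, $b$ is in turn a constituent of $b'$, so $P(b)=P(b')$. By the same lemma, $b$ and $b'$ have equal coefficients at all vertices.
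\end{proof}

\subsection{Reduced words}

\begin{lemma}\label{lem:faithful}
Given finitely many weight spaces of $A$, there is a reduced word $\bi$ whose Feigin homomorphism is injective on them. The same holds for $\tilde A$ with words $\tilde\bi$, where $\bi$ is reduced, and such words $\tilde\bi$ are reduced.
\end{lemma}
\begin{proof}
The kernel of $\Psi$ is the annihilator of the span of the monomials $f_{i_1}^{h_1}\cdots f_{i_r}^{h_r}$. For a long periodic word it meets the given weight spaces trivially. This span is unchanged by braid moves \cite{K93b} and by replacing $(i,i)$ with $(i)$, and these moves turn any word into a reduced one. Unfolding embeds one Weyl group in the other and sends reduced words to reduced words, so the moves lift to unfolded words.
\end{proof}

Let $\bi$ be a reduced word for $w$. For a dominant weight $\La$ and $1\le j\le r$, let $\bd(j,\La)$ have $k$-th entry $\langle h_{i_k},s_{i_{k+1}}\cdots s_{i_j}\La\rangle$ for $k\le j$, and $0$ for $k>j$. Put $\bc_\La=\bd(r,\La)$ and $\bd_j=\bd(j,\La_{i_j})$. The $\bd_j$ form a unitriangular basis of $\Z^r$.

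The unipotent quantum minor $D(w\La,\La)\in\Bup$ is the matrix coefficient $y\mapsto(v_{w\La},yv_\La)$ between extremal vectors. Let $A(w)\subset A$ be the quantum unipotent subgroup $A_q(\mathfrak n(w))$, in the convention where it contains the minors $D(w\La,\La)$. We use the following known results; part (ii) is Oya's quantum Chamber Ansatz.

\begin{theorem}[\cite{Kim,KO,Oya}]\label{th:cell}\
\begin{enumerate}[{\rm(i)}]
\item $\Psi(D(w\La,\La))=t^{\bc_\La}$, and $t^{\bc_\La}\Psi(\Bup_\bi)\subset q^\Z\Psi(\Bup_\bi)$. The union $\cA=\bigcup_\La t^{-\bc_\La}\Psi(A)$ is a subalgebra of $T$.
\item $t^{-\bd_j}\in\cA$ for $1\le j\le r$.
\item $A(w)$ is spanned by a subset of $\Bup_\bi$, and $\cA=\bigcup_\La t^{-\bc_\La}\Psi(A(w))$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:cell}
Let $\bi$ be reduced.
\begin{enumerate}[{\rm(i)}]
\item The monoid $\G=\{\bg\mid t^\bg\in\Psi(A)\}$ generates the group $\Z^r$.
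\item Every point of $\Z^r$ is $\lt Z$ for a homogeneous $Z\in\cA$.
\item Let $\B$ be admissible and $b\in\B_\bi$. If $Z\in\cA$ is homogeneous and $\lt Z=\lt b$, then $P(b)\subset P(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) $\G$ contains all $\bc_\La$, and contains $\bc_\La-\bd_j$ for a suitable $\La$.

(ii) Apply maximal divided powers of $e_{i_1},e_{i_2},\ldots$ in turn to the extremal vector of weight $s_{i_1}\cdots s_{i_j}\La_{i_j}$. This shows that the lexicographically largest exponent of $D(s_{i_1}\cdots s_{i_j}\La_{i_j},\La_{i_j})$ is $\bd_j$. By (B2) this is its value of $\lt$. Hence both $\bd_j$ and $-\bd_j$ are values of $\lt$ on $\cA$.

(iii) Write $t^{\bc_\La}Z=\Psi(z)$. Let $b_0$ be the constituent of $b$ in $\Bup$ with $\lt b_0=\lt b$. Choose $b_1\in\Bup$ with $\Psi(b_1)$ proportional to $t^{\bc_\La}\Psi(b_0)$. Lemma~\ref{lem:const} gives $P(b)\subset P(b_0)$ and $P(b_1)\subset P(z)$. Translating the second inclusion by $-\bc_\La$ gives $P(b_0)\subset P(Z)$.
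\end{proof}

\section{Valuations}\label{sec:val}

In this section $\bi$ is reduced and $\B$ is admissible. A \emph{valuation} of a $\K$-algebra is a real function $v$ on its non-zero elements such that $v(\K^\times)=0$, $v(YZ)=v(Y)+v(Z)$ and $v(Y+Z)\le\max(v(Y),v(Z))$.

\begin{theorem}\label{th:val}
For every valuation $v$ of $\Psi(A)$ there is a linear form $\omega$ such that $v(Y)=\max_{\supp Y}\omega$ for all non-zero homogeneous $Y\in\Psi(A)$. Consequently, for homogeneous $u$, the value $v(\Psi(u))$ is the maximum of $v(\Psi(b))$ over the constituents $b$ of $u$.
\end{theorem}

In finite type, a reduced word for the longest element gives $\Psi(A)\simeq A$. The theorem then applies to every valuation of $A$.

\begin{proof}
By Lemma~\ref{lem:cell}(i), the additive function $\bg\mapsto v(t^\bg)$ on $\G$ extends to a linear form $\omega$. By the same lemma, after multiplying $Y$ by a suitable $t^\bg$ with $\bg\in\G$, we may assume that $\supp Y\subset\G$.

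The associated graded algebra of $v$ is a domain. Let $y_\bg$ be the symbol of $t^\bg$ in it. It suffices to show that the $y_\bg$ with $\bg\in\G$ of a fixed weight are linearly independent. Take a shortest non-trivial relation $\sum\gamma_\bg y_\bg=0$. It involves two different points $\bg_0$ and $\bg_1$. By \eqref{eq:nondeg} there is $\bh\in\G$ with $\la(\bh,\bg_0)\ne\la(\bh,\bg_1)$. Apply $z\mapsto y_\bh z-q^{\la(\bh,\bg_0)}zy_\bh$ to the relation and cancel $y_\bh$ on the right. The result is a shorter non-trivial relation, a contradiction.

The last assertion follows from Lemma~\ref{lem:const}.
\end{proof}

For a given element $X$ of $T$ or $A$, we use the commuting operators
$$D_j(Y)=XY-q^jYX\qquad(j\in\Z).$$

\begin{prop}\label{prop:one}
Let $u\in A$ be homogeneous with $X=\Psi(u)\ne0$. Let $\phi(Y)=XYX^{-1}$ on the skew field of fractions of $T$. Suppose that, for each $i$, the span $V_i$ of the $\phi^k(\Psi(\xi_i))$ $(k\ge0)$ is finite-dimensional. Then $u$ has exactly one constituent.
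\end{prop}
\begin{proof}
We have $V_iX^n\subset T$ for large $n$. So an eigenvalue $\gamma$ of $\phi$ on $V_i$ satisfies $XZ=\gamma ZX$ for some non-zero $Z\in T$. Comparing leading terms gives $\gamma\in q^\Z$.

The algebra generated by the $V_i$ contains $\Psi(A)$, and $\phi$ acts locally finitely on it. It is therefore a $\Z$-graded domain, whose $j$-th piece is the generalized eigenspace for $q^j$. Let $\deg^+Y$ and $\deg^-Y$ be the largest and smallest degrees occurring in $Y$. Then $\deg^+$ and $-\deg^-$ are valuations of $\Psi(A)$, and both vanish at $X$.

By Theorem~\ref{th:val}, each constituent $b$ of $u$ satisfies
$$0\le\deg^-\Psi(b)\le\deg^+\Psi(b)\le0 .$$
Let $\omega$ be the form attached to $\deg^+$, and let $F$ be the face of $P(u)$ on which $\omega$ attains its maximum $0$. Since $P(b)\subset P(u)$, the support of every constituent meets $F$. By Lemma~\ref{lem:const}(i), it suffices to show that $F$ is a point.

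Let $\bh$ be a vertex of $F$. Let $\bg\in\G$ and put $j=\omega(\bg)$. For large $n$, the element
$$D_j^n(t^\bg)=(\phi-q^j)^n(t^\bg)\,X^n\in\Psi(A)$$
is zero or has $\deg^+<j$. Hence $\bg+n\bh$ is not in its support. But $\bh$ is a vertex of $P(u)$, so the coefficient at $\bg+n\bh$ is a non-zero multiple of $(q^{\la(\bh,\bg)}-q^j)^n$. Thus $\la(\bh,\bg)=\omega(\bg)$ for all $\bg\in\G$. By Lemma~\ref{lem:cell}(i) and \eqref{eq:nondeg}, this determines $\bh$.
\end{proof}

\section{Serre relations}\label{sec:serre}

\subsection{Strict vertices}
Let $\bi$ be reduced, let $\B$ be admissible, and let $b\in\B_\bi$. Put $X=\Psi(b)$ and $\ba^\pm=\ba^\pm(b)$. Consider the following conditions.
\begin{enumerate}[({S}1)]
\item For $\bh\in\supp b$, we have $\la(\ba^-,\bh)>0$ unless $\bh=\ba^-$, and $\la(\ba^+,\bh)<0$ unless $\bh=\ba^+$.
\item For each $n\ge1$ there is $b_n\in\B_\bi$ with $\ba^\pm(b_n)=n\ba^\pm$.
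\end{enumerate}

\begin{lemma}\label{lem:strict}
If each $b^n$ is proportional to some $b_n\in\B$, then {\rm(S1)} and {\rm(S2)} hold.
\end{lemma}
\begin{proof}
(S2) is clear. Suppose that the first half of (S1) fails. Among the non-zero $\be\in\E$ with $\ba^-+\be\in\supp b$ and $\la(\ba^-,\be)\le0$, choose a minimal one, and put $\theta=\la(\ba^-,\be)$.

By minimality, $\be$ is not a sum of two or more non-zero elements of $\supp b-\ba^-$. So in each contribution to the coefficient of $X^n$ at $n\ba^-+\be$, all factors but one are the term at $\ba^-$. Hence
$$q^{n\theta/2}\,c_{n\ba^-+\be}(b_n)=\pm\,c_{\ba^-+\be}(b)\sum_{k=0}^{n-1}q^{(2k+1)\theta/2}.$$
If $\theta<0$, the lowest degree of the right side tends to $-\infty$. If $\theta=0$, its coefficients are unbounded. Both contradict (B3). The second half of (S1) is proved in the same way, with $\ba^+-\be$ in place of $\ba^-+\be$.
\end{proof}

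For non-zero $Y\in T$, set
$$\mu^-(Y)=\min_{\bh\in\supp Y}\la(\ba^-,\bh),\qquad \mu^+(Y)=\max_{\bh\in\supp Y}\la(\ba^+,\bh).$$
These functions are additive on products. Put $\mu^\pm(0)=\mp\infty$.

\begin{prop}\label{prop:serre}
Assume {\rm(S1)} and {\rm(S2)}. For every non-zero homogeneous $Y\in\cA$, we have $\mu^-(Y)\le\mu^+(Y)$ and
$$\Bigl(\prod_{j=\mu^-(Y)}^{\mu^+(Y)}D_j\Bigr)Y=0 .$$
\end{prop}
\begin{proof}
Let $Y^\pm$ be the sum of the terms of $Y$ at which $\mu^\pm(Y)$ is attained. By (S1), $D_j$ neither lowers $\mu^-$ nor raises $\mu^+$. Moreover, the part of $D_jY$ on which $\la(\ba^\pm,\cdot)$ equals $\mu^\pm(Y)$ is, up to sign,
\begin{equation}\label{eq:initial}
(q^{\mu^\pm(Y)}-q^j)\,Y^\pm\,t^{\ba^\pm}.
\end{equation}
So $D_j$ changes $\mu^\pm(Y)$ exactly when $j=\mu^\pm(Y)$.

Suppose that $\mu^-(Y)>\mu^+(Y)$. Define $Y_0=Y$ and $Y_{n+1}=D_{\mu^+(Y_n)}Y_n$. By induction,
$$\mu^-(Y_n)=\mu^-(Y),\qquad \mu^+(Y_n)\le\mu^+(Y)-n .$$
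Fix $\bh\in\supp Y^-$. By \eqref{eq:initial} and (B2),
$$n\ba^-+\bh\ \in\ \supp Y_n\ \subset\ n\ba^-+\supp Y+\E .$$
The monoid $\E$ is finitely generated, and $\eta$ is negative on its generators. Hence the vectors $\lt Y_n-n\ba^-$ take only finitely many values.

By Lemma~\ref{lem:cell}(ii), we can choose homogeneous $Z_n\in\cA$ from a finite set so that $\lt(Y_nZ_n)=n\ba^-=\lt b_n$. By Lemma~\ref{lem:cell}(iii), $n\ba^+\in P(Y_nZ_n)$. Therefore
$$0=\la(\ba^+,n\ba^+)\le\mu^+(Y_nZ_n)\le\mu^+(Y)-n+\mu^+(Z_n),$$
which is false for large $n$. This proves the inequality.

Let $Y'$ be the result of applying the product in the statement to $Y$. Applying the factors in increasing order of $j$, we find $\mu^-(Y')>\mu^+(Y)\ge\mu^+(Y')$. By the inequality just proved, $Y'=0$.
\end{proof}

If $b$ has weight $\sum_k\beta_k\al_k$ and $Y=\Psi(y)\ne0$, with $y$ of weight $\sum_l\gamma_l\al_l$, then all exponents involved are non-negative. So, independently of $\bi$,
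\begin{equation}\label{eq:uniform}
|\mu^\pm(Y)|\le\sum_{k,l\in I}\beta_k\gamma_l\,|(\al_k,\al_l)| .
\end{equation}

\subsection{Proof of the Main Theorem}

\begin{theorem}\label{th:main}
Let $\B$ be an admissible basis. A non-zero $u\in A_\beta$ is a Serre element if and only if every power of $u$ is proportional to an element of $\B$. In this case, taking $X=u$, we have
\begin{equation}\label{eq:explicit}
\Bigl(\prod_{j=-N_i}^{N_i}D_j\Bigr)\xi_i=0,\qquad N_i=\sum_{k\in I}\beta_k|(\al_k,\al_i)| .
\end{equation}
\end{theorem}
\begin{proof}
Let $u$ be a Serre element and $n\ge1$. By Lemma~\ref{lem:faithful}, choose a reduced word for which $\Psi$ is injective on $A_{n\beta}$. A relation $\sum_k\gamma_ku^k\xi_iu^{m-k}=0$ gives $\sum_k\gamma_k\phi^k(\Psi(\xi_i))=0$, where $\phi$ is conjugation by $\Psi(u)$. So the hypothesis of Proposition~\ref{prop:one} holds for $u$, and hence for $u^n$. Thus $u^n$ is proportional to an element of $\B$.

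Conversely, suppose that all powers of $u$ are proportional to elements of $\B$. We may assume $u\in\B$. Let $y$ be the left side of \eqref{eq:explicit}, and let $\bi$ be any reduced word. If $\Psi(u)$ or $\Psi(\xi_i)$ is zero, then $\Psi(y)=0$. Otherwise $\Psi(y)=0$ by Lemma~\ref{lem:strict}, Proposition~\ref{prop:serre} and \eqref{eq:uniform}. By Lemma~\ref{lem:faithful}, $y=0$.
\end{proof}

We apply Theorem~\ref{th:main} to $\Bup$ and to $\B_R$. If $b\in\Bup$ and $b^n$ is proportional to an element of $\Bup$, then the factor is a power of $q$, since vertex coefficients are $1$. Similarly, if $M$ is simple and $[M]^n$ is proportional to a simple class, then the factor is a power of $q$, so $M^{\circ n}$ is simple. This proves that (a), (b) and (c) are equivalent. Finally, $b$ and $[M]$ are proportional and both have vertex coefficients $1$, so they are equal. \qed

\section{Applications}\label{sec:app}

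\subsection{Real simple modules}
Lemma~\ref{lem:powers} and the Main Theorem give the following.

\begin{corollary}\label{cor:aff}
Let $M$ be a self-dual real simple $R$-module with an affinization. Then $[M]\in\Bup$. Every quiver Hecke algebra with the same Cartan datum has a strongly real simple module with the same $q$-character as $M$.
\end{corollary}

The Main Theorem also shows that strongly real elements of $\Bup$ have characters with non-negative coefficients in all types.

\subsection{Cluster monomials}

\begin{corollary}\label{cor:cluster}
Let $u_1,\ldots,u_m\in A(w)$ be non-zero homogeneous elements that commute up to scalars. Suppose that $A(w)$ lies in the subalgebra of its skew field of fractions generated by the $u_k^{\pm1}$. Then every monomial $u$ in the $u_k$ is proportional to an element of $\Bup$ which is the class of a strongly real simple $R$-module.
\end{corollary}
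\begin{proof}
Take a reduced word for $w$. Conjugation by $u$ is diagonalizable on the algebra generated by the $u_k^{\pm1}$. Conjugation by $\Psi(u)$ also rescales each $t^{\pm\bc_\La}$, since $D(w\La,\La)$ commutes up to a power of $q$ with the homogeneous elements of $A(w)$ \cite{Kim}. By Theorem~\ref{th:cell}(iii), Proposition~\ref{prop:one} applies to $u$.

Since $A(w)$ is spanned by a subset of $\Bup_\bi$, the element $u$ is proportional to an element of $\Bup$. The same holds for its powers. Now apply Theorem~\ref{th:main} and the Main Theorem.
\end{proof}

By the quantum Laurent phenomenon, the hypothesis holds for each cluster of any quantum cluster structure on $A(w)$ with homogeneous variables, in particular that of \cite{GY}. For that structure, the assertion about $\Bup$ is the theorem of \cite{KKKO,Qin1,McN}.

\subsection{Leclerc's product formula}

\begin{theorem}\label{th:Lec}
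An element $b\in\Bup$ is strongly real if and only if $\tilde b$ is real. In this case, for $b'\in\Bup$, either $bb'\in q^\Z\Bup$ or
$$bb'=q^mb_1+q^sb_2+\sum_{c\in\Bup\setminus\{b_1,b_2\}}\gamma_c\,c,$$
where $b_1,b_2\in\Bup$ are distinct, $m<s$, and $\gamma_c\in q^{m+1}\Z[q]\cap q^{s-1}\Z[q^{-1}]$.
\end{theorem}
\begin{proof}
If $\tilde b$ is real, it is strongly real by Lemma~\ref{lem:powers}. Then so is $b$, by Theorem~\ref{th:fold}(ii) and comparison of vertex coefficients.

Conversely, let $b$ be strongly real, and let $\bi$ be reduced with $\Psi(b)\neq0$. By Theorem~\ref{th:upper}, the unfoldings of the powers of $b$ give (S2) for $\tilde b$ and $\tilde\bi$. For generic small $\varepsilon>0$, the form $\omega=-\la(\ba^-,\cdot)-\varepsilon\eta$ is regular, and $\bp_\omega(b)=\ba^-$ by Lemma~\ref{lem:strict}. Hence $\bp_{\tilde\omega}(\tilde b)=\tilde\ba^-$. Every other $\bg\in\supp\tilde b$ therefore satisfies
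$$\la(\tilde\ba^-,\bg)>-\varepsilon\tilde\eta(\bg-\tilde\ba^-)>0 .$$
This and its mirror image give (S1) for $\tilde b$. As in the proof of Theorem~\ref{th:main}, using the second part of Lemma~\ref{lem:faithful}, we conclude that $\tilde b$ is a Serre element. So it is real.

Write $\tilde b=[M]$ and $\tilde b'=[N]$ over $\tilde R$, of weights $\beta$ and $\gamma$. By \cite[\S4]{KKKO}, the stated alternative holds for $\tilde b\tilde b'$. The term of lowest degree is $q^{-(\ell+(\beta,\gamma))/2}$ times the self-dual class of the head $M\diamond N$ of $M\circ N$, where $\ell$ is the degree of the R-matrix $M\circ N\to N\circ M$. The two extreme terms are $\sigma$-invariant. Taking traces gives the assertion for $bb'$, up to the signs of the extreme terms.

To fix the signs, take $\bi$ so that the Feigin homomorphisms are injective on all weights occurring below; this is possible by \eqref{eq:uniform}. By \cite[Th.~4.1.1]{KKKO}, the module $M^{\circ n}\diamond N$ occurs in $D_{j_1}\cdots D_{j_n}[N]$ unless some $j_k$ equals $-\ell$. So Proposition~\ref{prop:serre} gives $-\ell\ge\mu^-(\tilde b')$.

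For $\omega$ as above, the constituent carrying the $\tilde\omega$-maximal vertex of $P(\tilde b\tilde b')$ has coefficient $q^{(\mu^-(\tilde b')-(\beta,\gamma))/2}$. It must therefore be the term of lowest degree. Thus $b_1$ carries a vertex of $P(bb')$, and its coefficient is positive by Theorem~\ref{th:upper}. The same argument with the factors reversed treats $b_2$.
\end{proof}

\section{Examples}\label{sec:ex}

We write $L(i,j)$ for the one-dimensional module supported on the word $(i,j)$.

\begin{example}
In type $A_2$, take $\bi=(1,2,1)$. The classes $b=[L(1,2)]$ and $b'=[L(2,1)]$ map to the commuting monomials $t^{(1,1,0)}$ and $t^{(0,1,1)}$. For $u=\gamma b+\gamma'b'$ we have
$$u^k\xi_2u^{n-k}=\xi_2\,(q^{-1}\gamma b+q\gamma'b')^k\,u^{n-k}.$$
These elements are linearly independent when $\gamma\gamma'\ne0$. So the Serre condition singles out the two basis elements of this weight.
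\end{example}

\begin{example}
In type $A_1^{(1)}$, take $\bi=(0,1,0,1)$ and $b=[L(0,1)]$. Then $\ba^-=(1,1,0,0)$, $\ba^+=(0,0,1,1)$ and $\la(\ba^-,\ba^+)=0$. So (S1) fails, and $b$ is not a Serre element.
\end{example}

\begin{example}
Let $\mathfrak F^{\mathcal D}$ be a duality functor constructed from affinizations, with source of finite type. The functors of \cite{KP} from type $C_\ell$ to type $A_\ell$, and from type $A_{\ell-1}$ to type $B_\ell$, are of this kind. By \cite[Th.~4.3, 4.4]{KP}, $\mathfrak F^{\mathcal D}$ is a tensor functor sending simple modules to simple modules or zero. So it sends strongly real modules to strongly real modules or zero. By the Main Theorem, the induced map of Grothendieck rings sends each strongly real element of the upper global basis either to zero or, up to a power of $q^{1/2}$, to a strongly real element of the upper global basis.
\end{example}

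\end{document}
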